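\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\def\R{\mathbb R}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cD{\mathcal D}\def\cG{\mathcal G}
\def\cH{\mathcal H}\def\cJ{\mathcal J}\def\cL{\mathcal L}\def\cN{\mathcal N}
\def\cZ{\mathcal Z}

\begin{document}
\title{The X-ray transform and conformal boundary rigidity on sub-Riemannian manifolds of step two}
\author{Claude}
\date{Autonomous unpublished manuscript}

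\begin{abstract}
We study the X-ray transform on sub-Riemannian manifolds of step two, with no symmetry assumption. On a simple manifold, geodesics of bounded charge recover every singularity of a function. This includes the singularities conormal to the distribution, where the Bolker condition fails along every geodesic. The kernel is therefore finite dimensional and smooth. It is trivial, with a stability estimate, for real-analytic structures, for an open dense set of smooth structures, and for every smooth structure on a small domain. In these cases boundary distances determine the metric locally in its conformal class, with H\"older stability. The results cover contact three-manifolds. The proof starts from an exact inversion formula on step-two Carnot groups and carries it to variable coefficients. For real-analytic structures we obtain injectivity in every step.
\end{abstract}

\maketitle
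\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $M$ be a compact manifold with boundary, carrying a distribution $D\subset TM$ and a metric $g$ on $D$. A covector $z$ launches a geodesic $\gamma_z$, and the \emph{X-ray transform} of a function $f$ is
\[
If(z):=\int f(\gamma_z(t))\,dt,
\]
the integral running from boundary to boundary. Flynn proved injectivity on the Heisenberg group \cite{F1} and on $H$-type groups \cite{F2} using the group Fourier transform, and proposed extending the theory to manifolds with less symmetry \cite[Section 8]{F2}. We carry out this extension for distributions of \emph{step two}, meaning $D+[D,D]=TM$.

Our results concern \emph{simple} manifolds, which have a calibrated geodesic in every horizontal direction (Definition \ref{d:simple}). Small balls in any sub-Riemannian manifold are simple, and so are all Euclidean balls in step-two Carnot groups. Below, $\cG\subset T^*M^\circ$ is the open set of covectors whose geodesics cross $M$.

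\begin{thmA}\label{tA}
Let $(M,D,g)$ be simple and of step two, and let $K\subset M^\circ$ be compact. There are an open set $\Gamma\Subset\cG$ and a $C^\infty$ neighborhood $\cN$ of $(D,g)$ with the following properties.
\begin{itemize}
\item[(a)] For every structure in $\cN$, the distributions $f$ supported in $K$ with $If=0$ on $\Gamma$ form a finite dimensional space of smooth functions.
\item[(b)] The set $\cN_0$ of structures for which this space is trivial is open and dense in $\cN$, and contains all its real-analytic members. With $C$ locally uniform on $\cN_0$,
\begin{equation}\label{e:stab}
\|f\|_{L^2}\le C\|If\|_{H^3(\Gamma)},\qquad \supp f\subset K.
\end{equation}
\item[(c)] There is $r>0$ such that \eqref{e:stab} holds uniformly for all structures in $\cN$ if, in addition, $\supp f$ has coordinate diameter at most $r$.
\end{itemize}
\end{thmA}

The X-ray transform is the linearization of the boundary distance function under a conformal change of metric. Write $d_j$ for the distance of a metric $g_j$ on $D$, restricted to pairs of boundary points at finite distance.

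\begin{thmA}\label{tB}
Let $(D,g_0)\in\cN_0$ and $\frac12<\theta<1$. There are $N,\varepsilon,C>0$ such that any two conformal metrics $g_1,g_2$ on $D$ which agree outside $K$ and satisfy $\|g_j-g_0\|_{C^N}<\varepsilon$ obey
\[
\|g_1-g_2\|_{C^1}\le C\sup|d_1-d_2|^\theta .
\]
\end{thmA}

\begin{corA}\label{cC}
Let $\Omega$ be a closed Euclidean ball in the exponential coordinates of a step-two Carnot group, or a sufficiently small closed coordinate ball about an interior point of any smooth step-two manifold. Two conformal metrics on $D|_\Omega$ that are close enough to the given metric in $C^\infty$, and have the same boundary distance function, are equal.
\end{corA}

The stability estimate of \cite{F2} uses one charge and has the exact loss of derivatives, but it holds at one central frequency at a time and excludes the first Heisenberg group. The estimate \eqref{e:stab} holds at all frequencies at once, on every step-two Carnot group, and survives perturbation of both $D$ and $g$. It concerns compactly supported functions, so it does not contain the $L^1$ theorems of \cite{F1,F2}. For left-invariant Riemannian metrics on these groups see \cite{PS}.

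In Riemannian geometry, injectivity is known on simple manifolds \cite{Mu} and under a convex foliation condition \cite{UV}. The microlocal theory for general families of curves \cite{Gu,FSU,MST} depends on the Bolker condition. To recover a covector $\eta$, one needs a curve conormal to $\eta$ whose velocity can be varied so as to change its pairing with $\eta$. Sub-Riemannian velocities lie in $D$, so this fails along every geodesic when $\eta$ annihilates $D$. The failure matters. On the first Heisenberg group the transform over horizontal lines annihilates half of the spectrum of the sub-Laplacian \cite{St}. Degenerate canonical relations of other restricted transforms are studied in \cite{GU}.

Our main step is to recover the covectors that annihilate $D$. Gelfand and Graev \cite{GG} observed that in Euclidean space the derivative of the Hilbert transform along a line, with respect to its direction, is determined by X-ray data. In step two this derivative also involves the first moment of the function along the line. We show that if the function is $\Delta f$, with $\Delta$ the sub-Laplacian, then the moment is determined by first derivatives of $If$ in the charge. On Carnot groups this gives an exact inversion formula (Theorem \ref{t:inv}). On a manifold there is a remainder with as many derivatives as the main term. Integration by parts in the initial covector reduces it to further data and a term that can be absorbed.

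The passage from analytic to generic structures, and the use of interpolation in Theorem \ref{tB}, follow the scheme of Stefanov and Uhlmann \cite{SU}. The analytic case combines a theorem of Mazzucchelli, Salo and Tzou \cite{MST} with one of Bony \cite{Bo}.

Section \ref{s:main} states the results behind Theorem \ref{tA}. Section \ref{s:geom} treats the geodesic flow, Section \ref{s:identity} the inversion identity, and Section \ref{s:semi} its remainder. The proofs are completed in Section \ref{s:proofs}.

\subsection{Sub-Riemannian structures}
Throughout, $M$ is connected, of dimension $n$ and with nonempty boundary, and $D$ is a smooth subbundle of rank $k\ge2$. We identify a structure $(D,g)$ with its Hamiltonian $H(z)=\frac12\big|z|_D\big|^2$ and give structures the $C^\infty$ topology. We fix a real-analytic atlas on $M$. Real-analytic structures are dense, by Grauert's embedding theorem \cite{Gr} and polynomial approximation.

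If $\eta\in T_x^*M$ annihilates $D$, its \emph{Levi form} is the skew form $\omega_\eta(Y_x,Y'_x):=\eta([Y,Y'])$ on $D_x$, where $Y,Y'$ are sections of $D$. In step two, $\omega_\eta\ne0$ whenever $\eta\neq0$. We make no assumption on its rank.

\subsection{Geodesics and the X-ray transform}
Let $\Phi_t$ be the Hamiltonian flow of $H$, and $\gamma_z(t)$ the base point of $\Phi_t(z)$. By a geodesic we mean such a curve; see \cite{ABB} for background. Let $\cG$ be the set of $z\in T^*M^\circ$ for which $\gamma_z$ first meets $\partial M$ at finite times $t_-<0<t_+$, does so transversally, and is injective on $[t_-,t_+]$. These conditions are open in $z$ and in the structure. For $z\in\cG$ the integral $If(z)$ is taken over $[t_-,t_+]$. Since $(z,t)\mapsto\gamma_z(t)$ is a submersion, $I$ extends to a map $\mathcal E'(M^\circ)\to\mathcal D'(\cG)$.

\begin{definition}\label{d:simple}
A covector $z\in\cG$ at $x$ is \emph{calibrated} if $z=dS(x)$ for some $S\in C^\infty(M)$ with $H(dS)\equiv\frac12$. We call $(M,D,g)$ \emph{simple} if for every $x\in M^\circ$ there is a continuous odd map $v\mapsto z(v)$, from the unit sphere of $D_x$ to the calibrated covectors at $x$, with $\dot\gamma_{z(v)}(0)=v$.
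\end{definition}

\begin{example}\label{ex}
In a step-two Carnot group let $S=v\cdot x_H$, where $x_H$ is the horizontal exponential coordinate. The geodesics it calibrates are affine lines, so Euclidean balls are simple.

Near a point of any manifold, let $z(v)$ vanish on a fixed complement of $D$. These covectors form a bounded set, so the method of characteristics gives $S$ on a ball of uniform size. Their geodesics have bounded acceleration and speed bounded below. In a small coordinate ball $\{|y|\le r\}$ they are therefore injective, and $|y|^2$ is strictly convex along them. Hence small balls are simple.
\end{example}

\section{Main Results}\label{s:main}

For $z\in\cG$ and a covector $\eta$ at the same point, put $J_{z,\eta}(t):=\partial_s\gamma_{z+s\eta}(t)|_{s=0}$. We say that $\eta$ is \emph{conjugate along} $\gamma_z$ if $J_{z,\eta}$ vanishes at some nonzero $t\in[t_-,t_+]$.

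\begin{definition}
Let $\Gamma\subset\cG$ be open. A nonzero $\eta\in T_x^*M^\circ$ is \emph{visible from} $\Gamma$ in either of the following cases.
\begin{itemize}
\item[(V1)] $\eta|_D\ne0$, and there is $z\in\Gamma\cap T_x^*M$ such that $\eta(\dot\gamma_z(0))=0$ and $\eta$ is not conjugate along $\gamma_z$.
\item[(V2)] $\eta|_D=0$, and some covector is joined to its negative by a path in $\Gamma\cap T_x^*M$ such that, for every $z$ on the path, $\omega_\eta(\dot\gamma_z(0),\cdot)\ne0$ and $\eta$ is not conjugate along $\gamma_z$.
\end{itemize}
\end{definition}

\begin{proposition}\label{p:simple}
On a simple manifold, every covector over $M^\circ$ that does not annihilate $D+[D,D]$ is visible from any open set containing the calibrated covectors.
\end{proposition}

\begin{theorem}[Recovery of Singularities]\label{t:WF}
If $f\in\mathcal E'(M^\circ)$ and $If$ is smooth on $\Gamma$, then no covector visible from $\Gamma$ lies in $\mathrm{WF}(f)$.
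\end{theorem}

\begin{theorem}[Stability]\label{t:stab}
Suppose every nonzero covector over the compact set $K\subset M^\circ$ is visible from $\Gamma$. There are $\chi\in C_c^\infty(\Gamma)$ and a neighborhood of $(D,g)$ on which, for all $s\ge0$ and all $N$,
\[
\|f\|_{H^{s-3}}\le C\big(\|\chi If\|_{H^s}+\|f\|_{H^{-N}}\big),\qquad \supp f\subset K.
\]
For fixed $s$ and $N$, the constant is locally uniform in the structure.
\end{theorem}

For analytic structures, (V1) suffices and the step is arbitrary.

\begin{theorem}[Analytic Injectivity]\label{t:analytic}
Let $(D,g)$ be real-analytic and bracket generating. Suppose every covector over $K$ that does not annihilate $D$ is visible from $\Gamma$. If $\supp f\subset K$ and $If=0$ on $\Gamma$, then $f=0$. In particular $I$ is injective on $\mathcal E'(M^\circ)$ for every simple, real-analytic, bracket generating structure.
\end{theorem}

To state the inversion formula we introduce coordinates, which are also used on general manifolds. Take a local orthonormal frame $X_1,\dots,X_k$ of $D$ and complete it to a frame of $TM$ by $T_1,\dots,T_{n-k}$. Write a covector at $y$ as $(y,b)$, where $b=(v,\lambda)$, $v_i=z(X_i)$ and $\lambda_\ell=z(T_\ell)$. Following \cite{F2}, we call $\lambda$ the \emph{charge}. For constant $v$ put $X_v=\sum v_iX_i$, and define $c_i^\ell(y,v)$ and $A_i$ by
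\[
[X_v,X_i]=A_i \bmod D,\qquad A_i=\sum_\ell c_i^\ell T_\ell .
\]
With $\Delta=\sum X_i^2$, set
\begin{equation}\label{e:L}
\cL_i:=X_i\big(\Delta+2A\cdot\partial_v\big)+\tfrac12A_i\big(X\cdot\partial_v+3T\cdot\partial_\lambda\big).
\end{equation}
Here a dot denotes a sum over the index, and vector fields act in $y$ at fixed $b$.

\begin{theorem}[Inversion Formula]\label{t:inv}
Let $G$ be a step-two Carnot group with a left-invariant frame, the $T_\ell$ spanning the second layer. For $f\in C_c^\infty(G)$, $v\ne0$, and any smooth path from $-v$ to $v$ in $\R^k\setminus\{0\}$,
\[
2\,\mathrm{p.v.}\!\int_\R(\Delta f)(y\exp tX_v)\,\frac{dt}t=\int_{-v}^{v}\sum_i(\cL_iIf)(y,w,0)\,dw_i ,
\]
where $I$ is taken in any Euclidean ball whose interior contains $y$ and $\supp f$.
\end{theorem}

The Hilbert transform on the left has square $-\pi^2$ on $L^2(G)$. Thus the first jet of $If$ at zero charge gives $\Delta f$, and hence $f$.

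\section{Sub-Riemannian Geometry}\label{s:geom}

\subsection{Variations of geodesics}
Work in a chart with a frame as above, and with $b$ in a bounded set. We write $O(t^j)$ for $t^j$ times a smooth function, matrix or vector field. Define
\[
Ef(y)=E_{b,t}f(y):=f(\gamma_{y,b}(t)).
\]
For small $t$ this is the pullback by a local diffeomorphism $\kappa_{b,t}$. Hence there are vector fields in $y$, depending on $(b,t)$, such that
\[
EX_i=\tilde X_iE,\qquad \partial_{b_j}E=V_jE,\qquad \partial_tE=V_tE .
\]
We write $V_{v_i}$ and $V_{\lambda_\ell}$ for the two kinds of $V_j$.

\begin{lemma}\label{l:expand}
Let $\cZ$ be the set of vector fields $\sum_iO(t)X_i+O(t^2)$. Modulo $\cZ$,
\[
\tilde X_i=X_i+tA_i,\qquad t^{-1}V_{v_i}=X_i+\tfrac t2A_i,\qquad
t^{-2}V_{\lambda_\ell}=\sum_ic_i^\ell\big(\tfrac12X_i+\tfrac t3A_i\big).
\]
\end{lemma}
\begin{proof}
Let $u_i=v_i\circ\Phi_t$. Hamilton's equations give
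\[
V_t=\sum_i u_i\tilde X_i,\qquad u_i=v_i+t\,z([X_v,X_i])+O(t^2).
\]
Since $\partial_t\tilde X_i=[V_t,\tilde X_i]$, the first formula follows. Equality of mixed derivatives of $E$ gives $\partial_tV_j=\partial_{b_j}V_t-[V_j,V_t]$. As $\partial_{b_j}\tilde X_i=[V_j,\tilde X_i]$, this reads
\begin{equation}\label{e:var}
\partial_tV_j=\sum_i(\partial_{b_j}u_i-V_ju_i)\tilde X_i,\qquad V_j|_{t=0}=0 .
\end{equation}
Now $V_ju_i=O(t^2)$, $\partial_{v_j}u_i=\delta_{ij}+O(t)$ and $\partial_{\lambda_\ell}u_i=tc_i^\ell+O(t^2)$. Integrate \eqref{e:var} in $t$.
\end{proof}

For a covector $\xi$ at $y$, set
\begin{gather*}
p_i=\xi(X_i),\quad \tilde p_i=\xi(\tilde X_i),\quad \alpha_i=\xi(A_i),\quad \mu_\ell=\xi(T_\ell),\\
\phi_j=\xi(V_j),\quad q_i=t^{-1}\phi_{v_i},\quad \psi=\sum_\ell\mu_\ell\,\phi_{\lambda_\ell}.
\end{gather*}
The functions $p$, $\alpha$, $\mu$ do not depend on $t$. By Lemma \ref{l:expand},
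\begin{equation}\label{e:symbols}
\begin{gathered}
\tilde p=p+t\alpha+O(t)p+O(t^2),\qquad q=p+\tfrac t2\alpha+O(t)p+O(t^2),\\
\psi=\tfrac{t^2}2\alpha\cdot p+\tfrac{t^3}3|\alpha|^2+O(t^3)p+O(t^4).
\end{gathered}
\end{equation}

\begin{lemma}\label{l:ideal}
Near a compact set on which $\alpha\ne0$, and for $|t|\le t_0$ with $t_0$ small,
\begin{align}
t^3&=O(1)\psi+t^2\textstyle\sum_iO(1)q_i,\label{e:t3}\\
t&=\textstyle\sum_iO(1)\tilde p_i+\sum_iO(1)q_i.\label{e:t1}
\end{align}
\end{lemma}
\begin{proof}
We have $p=q-\frac t2\alpha+O(t)q+O(t^2)$. Substituting into \eqref{e:symbols} gives
\[
\psi=\tfrac{t^3}{12}\big(|\alpha|^2+O(t)\big)+O(t^2)q,\qquad
\alpha\cdot(\tilde p-q)=\tfrac t2\big(|\alpha|^2+O(t)\big)+O(t)q.\qedhere
\]
\end{proof}

\subsection{Conjugate covectors}

\begin{lemma}\label{l:open}
\textup{(a)} $J_{z,\xi}(t)=0$ if and only if $\xi\cdot dy$ is, at $z$, the pullback of a covector under $(y,b)\mapsto\gamma_{y,b}(t)$.

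\textup{(b)} Where $(p,\alpha)\neq0$, the condition that $\xi$ is not conjugate along $\gamma_z$ is open in $z$, $\xi$ and the structure.

\textup{(c)} Visibility from $\Gamma$ is open in the covector and the structure.
\end{lemma}
\begin{proof}
The symplectic form identifies vertical vectors of $T^*M$ with covectors pulled back from $M$, and $J_{z,\xi}(t)=0$ says that $d\Phi_t$ maps the vertical vector $\xi$ to a vertical vector. This proves (a).

For small $t$, the condition in (a) says that all $\phi_j$ vanish. For $0<|t|\le t_0$ this is excluded, locally uniformly, by \eqref{e:symbols} if $p\ne0$ and by \eqref{e:t3} if $\alpha\ne0$. The remaining times form a compact set, which gives (b).

In case (V1), $z$ can be perturbed so as to keep $p\cdot v=0$. In case (V2) we have $\alpha_i=\omega_\eta(X_v,X_i)$, so $\alpha\ne0$ on the path, and (b) applies along it. A nearby covector either satisfies (V2), or has $p\ne0$. In the latter case $p\cdot v$ vanishes somewhere on the path, since its values at the ends are opposite, and (V1) holds.
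\end{proof}

\subsection{Calibrated geodesics}

\begin{proof}[Proof of Proposition \ref{p:simple}]
Let $S$ calibrate $z$, and let $Y=\sum(X_iS)X_i$. The symplectic map $\zeta\mapsto\zeta+dS$ preserves fibers and pulls $H$ back to $\frac12+\zeta(Y)+H(\zeta)$. Linearizing Hamilton's equations along the zero section shows that $J=J_{z,\eta}$ solves
\[
\dot J=(\partial Y)J+\partial_\zeta H(\zeta),\qquad \dot\zeta=-(\partial Y)^T\zeta,\qquad (J,\zeta)(0)=(0,\eta).
\]
Hence $\frac d{dt}\zeta(J)=2H(\zeta)\geq 0$ and $\frac d{dt}\zeta(X_i)=\zeta([Y,X_i])$. If $J(t)=0$ for some $t\ne0$, then $\zeta$ annihilates $D$ between $0$ and $t$. Therefore $\eta|_D=0$ and $\omega_\eta(\dot\gamma_z(0),\cdot)=0$.

If $\eta|_D\ne0$, take $z(v)$ with $\eta(v)=0$. Otherwise $\omega_\eta\ne0$, so it is nondegenerate on some two-plane in $D_x$. The image under $v\mapsto z(v)$ of a half circle in that plane is a path as in (V2).
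\end{proof}

\begin{lemma}\label{l:min}
Let $z$ be calibrated. For all covectors near $z$ and all structures near $(D,g)$, the corresponding geodesic minimizes length in $M$ between its endpoints.
\end{lemma}
\begin{proof}
Let $S$ and $Y$ be as above. A neighborhood of $\gamma_z$ is a flow box for $Y$. Perturb the Cauchy data of $S$ on a transversal and apply the method of characteristics. This gives a solution of the perturbed eikonal equation, on a fixed neighborhood $\mathcal T$ of $\gamma_z$, which calibrates the perturbed geodesic. That geodesic thus minimizes among curves in $\mathcal T$.

Suppose that along a sequence of perturbations tending to zero there are shorter curves $c_j$, parameterized by arclength. Let $L$ be the length of $\gamma_z$. Then $c_j$ has length at most $L+o(1)$, while $\int_{c_j}dS=L+o(1)$, and the perturbed horizontal gradient of $S$ tends to the unit field $Y$. So the lengths tend to $L$, and $\dot c_j-Y(c_j)\to0$ in $L^2$. By Gronwall's inequality $c_j\to\gamma_z$ uniformly. Then $c_j\subset\mathcal T$ for large $j$, a contradiction.
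\end{proof}

\section{The Inversion Identity}\label{s:identity}

Give $X_i$, $T_\ell$ and $t$ the degrees $1$, $2$ and $-1$. Let $\cD^d$ consist of the sums of operators $O(t^j)Y_1\cdots Y_l$ of degree at most $d$, where $j\geq0$ and each $Y_i$ belongs to the frame. Then $\cD^d\cD^{d'}\subset\cD^{d+d'}$ and $\cZ\subset\cD^0$. Moving a smooth coefficient past a frame field, or commuting $T_\ell$ with a frame field, produces only terms of lower degree.

\begin{proposition}\label{p:identity}
For each $j$,
\begin{equation}\label{e:identity}
t^{-1}\partial_{b_j}E\Delta f=\cL Ef+REf .
\end{equation}
Here $\cL=\cL_i$ if $b_j=v_i$, and $\cL=0$ if $b_j=\lambda_\ell$. The operator $R$ is a sum of terms $O(t^{j'})Y_1\cdots Y_l$ with $l\le3$ and degree at most $2$.
\end{proposition}
\begin{proof}
Let $\tilde\Delta=\sum\tilde X_i^2$, so that the left side is $t^{-1}V_j\tilde\Delta Ef$. By Lemma \ref{l:expand},
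\[
\tilde\Delta=\Delta+2tA\cdot X+t^2A\cdot A\mod\cD^1 .
\]
The same lemma and $\sum_\ell c_i^\ell T_\ell=A_i$ give
\begin{align*}
\Delta+2A\cdot V_v&=\tilde\Delta&&\bmod\cD^1,\\
X\cdot V_v+3T\cdot V_\lambda
&=t\Delta+\tfrac{t^2}2A\cdot X+3\big(\tfrac{t^2}2A\cdot X+\tfrac{t^3}3A\cdot A\big)=t\tilde\Delta&&\bmod\cD^0 .
\end{align*}
In \eqref{e:L} the derivatives in $b$ act first, so on $Ef$ they may be replaced by $V_v$ and $V_\lambda$. After this replacement,
\[
\cL_i=\big(X_i+\tfrac t2A_i\big)\tilde\Delta=t^{-1}V_{v_i}\tilde\Delta\mod\cD^2 .
\]
Finally $t^{-1}V_{\lambda_\ell}\in\cD^0$, so $t^{-1}V_{\lambda_\ell}\tilde\Delta\in\cD^2$. No term in this computation has more than three factors.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:inv}]
On $G$ we have $u_i=v_i+t\sum_\ell c_i^\ell\lambda_\ell+O(|\lambda|^2)$, independently of $y$. At $\lambda=0$ we have $Ef(y)=f(y\exp tX_v)$ and $\tilde X_i=X_i+tA_i$. By \eqref{e:var}, the formulas of Lemma \ref{l:expand} are then exact for all $t$. Since the $T_\ell$ are central, \eqref{e:identity} holds for $b_j=v_i$ with $R=0$. Integrating in $t$,
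\[
\partial_{v_i}\,\mathrm{p.v.}\!\int(\Delta f)(y\exp tX_v)\,\frac{dt}t=(\cL_iIf)(y,v,0).
\]
The principal value is odd in $v$, so integration along the path gives the formula.
\end{proof}

\section{Semiclassical Analysis}\label{s:semi}

In this section $(x_0,\eta_0)$ satisfies (V2). By Lemma \ref{l:open} there are a small ball $U$ about $(x_0,\eta_0)$ and a bounded connected open set $\cB\subset\R^n$, containing the path, such that on $\overline U\times\overline\cB$
\begin{equation}\label{e:H1}
(y,b)\in\Gamma,\qquad \alpha\ne0,\qquad \xi\text{ is not conjugate along }\gamma_{y,b}.
\end{equation}
Let $\cB_0$ be a ball about an end of the path, with $\pm\cB_0\subset\cB$. Since $\omega_{\eta_0}(X_v,\cdot)\ne0$ at that end, there are balls $\cB_1,\cB_2\Subset\cB_0$ such that, after shrinking $U$,
\begin{equation}\label{e:H2}
\xi([X_v,X_{v'}])\ne0\qquad\text{for }(y,\xi)\in\overline U,\ (v,\lambda)\in\overline\cB_1,\ (v',\lambda')\in\overline\cB_2 .
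\end{equation}
We use only \eqref{e:H1} and \eqref{e:H2}, which persist under perturbation of the structure. Each constant depends on finitely many derivatives of the frame, so all estimates are locally uniform in the structure.

\subsection{Symbols}
We use standard facts of semiclassical analysis \cite{Z}. Let $\vartheta$ be a cutoff in the chart, equal to one near the base of $\overline U$, and put
\[
\Op(a)w(x):=\vartheta(x)(2\pi h)^{-n}\iint e^{i(x-y)\cdot\xi/h}a(y,\xi)w(y)\,dy\,d\xi .
\]
For a vector field $Y$, integration by parts gives the exact formula
\begin{equation}\label{e:compose}
\Op(a)\,hY=\Op\big(i\xi(Y)a-h\dv_y(aY)\big).
\end{equation}

Fix $\beta,\tilde\beta\in C_c^\infty(U)$ with $\tilde\beta=1$ near $\supp\beta$, and set $P=\Op(\beta)$, $\tilde P=\Op(\tilde\beta)$. Fix $\chi\in C_c^\infty(\Gamma)$ equal to one near the covectors $(y,b)$ in \eqref{e:H1}. Let $f$ be a distribution supported in a fixed compact set $K\subset M^\circ$. A term is \emph{negligible} if its $L^2$ norm is at most $C_Nh^N\|f\|_{H^{-N}}$ for every $N$. The sign $\lesssim$ means inequality for small $h$, up to a constant factor and a negligible term (squared, in quadratic inequalities). Unmarked norms are $L^2$ norms.

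A \emph{symbol} is a smooth function $a(y,\xi,b,t)$, polynomial in $h$, supported in the product of $\supp\beta$ and a compact subset of $\cB$. For $|t|\le t_0$ define
\[
\cA_t[a]:=\int\Op\big(a(\cdot,\cdot,b,t)\big)E_{b,t}\,db .
\]
These operators are bounded on $L^2$, uniformly in $h$ and $t$. Write $a\equiv a'$ if $\cA_t[a]=\cA_t[a']$ for all $t$. Integrating $\partial_{b_j}(\Op(a)E)$ in $b$ and using \eqref{e:compose}, we get
\begin{equation}\label{e:ibp}
\phi_ja\equiv ih\big(\partial_{b_j}a-\dv_y(aV_j)\big).
\end{equation}

Let $\cJ^d$ consist of the sums of terms $h^lt^jp^\gamma a$, with $a$ a symbol and $2l+j+|\gamma|\ge d$. By \eqref{e:symbols}, one may replace $p$ by $q$ or $\tilde p$ in this definition. A derivative in $b$ preserves $\cJ^d$, a derivative in $y$ maps it to $\cJ^{d-1}$, and $V_j=O(t)$. Hence \eqref{e:ibp} shows that
\begin{equation}\label{e:rule}
\text{for } a\in\cJ^d,\text{ each of }\ tq_ia\ \text{ and }\ \psi a\ \text{ is equivalent to an element of }h\cJ^d .
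\end{equation}

\subsection{Localization in time}
Fix an even $\rho\in C_c^\infty(-1,1)$ equal to one near $0$, and put $\tau:=h^{3/10}$. What matters is that $h^{1/3}\ll\tau\ll h^{1/4}$.

\begin{lemma}\label{l:local}
If the symbol $a$ is independent of $t$, then for $s\ge0$
\[
\Big\|\int\rho(t/\tau)\cA_t[a]f\,dt\Big\|\lesssim h^s\|\chi If\|_{H^s}.
\]
\end{lemma}
\begin{proof}
Since $\xi\ne0$ on $\supp a$, the function $\int\Op(a)If(\cdot,b)\,db$ satisfies this bound. It differs from the function in the statement by
\[
\vartheta(x)(2\pi h)^{-n}\int e^{i(x-y)\cdot\xi/h}a(y,\xi,b)\big(1-\rho(t/\tau)\big)f(\gamma_{y,b}(t))\,dy\,d\xi\,db\,dt .
\]
We show that this is negligible, splitting the integral with $\rho(t/t_0)$.

Consider first $|t|\le t_0$. By \eqref{e:t3} and \eqref{e:rule}, for every $L$ we have $\cA_t[a]=(h/t^3)^L\cA_t[a_L]$ with $a_L$ a symbol. On the support of the integrand, $h/|t|^3\le Ch^{1/10}$.

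In the other part $|t|$ is bounded below. By \eqref{e:H1} and Lemma \ref{l:open}(a), $\xi\cdot dy$ does not vanish on the kernel of the differential of the submersion $(y,b)\mapsto\gamma_{y,b}(t)$. So there is a vector field $Z$ in $(y,b)$, smooth in $(\xi,t)$, which annihilates $f(\gamma_{y,b}(t))$ and satisfies $Z(y\cdot\xi)=1$. Each integration by parts with $Z$ gains a factor $h$. There are no boundary terms, as $f$ is supported in $K$.
\end{proof}

\subsection{The remainder}
Write $\|X^lw\|$ for the sum of the norms $\|X_{i_1}\cdots X_{i_l}w\|$, and set
\[
|w|_d:=\sum_{l=0}^dh^{-(d-l)/2}\|X^lw\|,\qquad d=0,1,2 .
\]
The next lemma says that a factor $t$ costs no more than a factor $hX_i$.

\begin{lemma}\label{l:bound}
Let $a\in\cJ^d$ with $d\le2$. For $w$ smooth and supported in $\supp\vartheta$, and uniformly in $|t|\le t_0$,
\[
\|\cA_t[a]w\|\le Ch^d|w|_d .
\]
\end{lemma}
\begin{proof}
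We use induction on $d$, the case $d=0$ being clear. For $d=1,2$,
\[
\cJ^d=h\cJ^0+\textstyle\sum_i\tilde p_i\cJ^{d-1}+t\cJ^{d-1}.
\]
The first summand is handled by $h\|w\|\le h^d|w|_d$. Let $a\in\cJ^{d-1}$. By \eqref{e:compose} and $\tilde X_iE=EX_i$,
\[
\cA_t[\tilde p_ia]w=-ih\,\cA_t[a]X_iw-ih\,\cA_t[\dv_y(a\tilde X_i)]w,
\]
and both terms obey the bound.

It remains to treat $ta$. If $|t|\le h^{1/2}$, use the induction hypothesis and $|w|_{d-1}\le h^{1/2}|w|_d$. If $|t|\ge h^{1/2}$, use \eqref{e:t1} to write $ta$ as a sum of terms $\tilde p_ia'$ and $q_ia'$ with $a'\in\cJ^{d-1}$. The former have been treated. By \eqref{e:rule}, $\cA_t[q_ia']=(h/t)\cA_t[a'']$ with $a''\in\cJ^{d-1}$, and $h/|t|\le h^{1/2}$.
\end{proof}

\begin{lemma}\label{l:reduce}
Every $r\in t\cJ^3+h\cJ^2$ is equivalent to $a_0+hr'$, where the symbol $a_0$ is independent of $t$ and $r'\in\cJ^2$.
\end{lemma}
\begin{proof}
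We may discard terms equivalent to elements of $h\cJ^2$. Since
\[
t\cJ^3\subset t^4\cJ^0+\textstyle\sum_itq_i\cJ^2+h\cJ^2,
\]
\eqref{e:rule} reduces the claim to $r\in t^4\cJ^0$. Applying \eqref{e:t3} and then \eqref{e:rule} again, we may assume $r=ta\psi$ with $a$ a symbol.

By \eqref{e:symbols}, $t=2|\alpha|^{-2}\alpha\cdot(q-p)+O(t)p+O(t^2)$. Expanding $a$ at $t=0$, we obtain
\[
ta=a_1+\textstyle\sum_iq_ia_i'+a'',\qquad a_1:=-2|\alpha|^{-2}(\alpha\cdot p)\,a|_{t=0},
\]
with symbols $a'_i$ and with $a''\in\cJ^2$. The term $a''\psi$ is discarded by \eqref{e:rule}. So is $q_ia_i'\psi=tq_i\cdot(a_i'\psi/t)$, because $a_i'\psi/t\in\cJ^2$ by \eqref{e:symbols}. Finally, \eqref{e:ibp} gives
\[
a_1\psi\equiv ih\sum_\ell\partial_{\lambda_\ell}(\mu_\ell a_1)-ih\sum_\ell\dv_y(\mu_\ell a_1V_{\lambda_\ell}).
\]
The first sum is independent of $t$. The second lies in $h\cJ^2$, since $V_{\lambda_\ell}=O(t^2)$.
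\end{proof}

\subsection{Averaged Hilbert transforms}
For $W\in C_c^\infty(\R^n)$ define
\[
\cH[W]:=\mathrm{p.v.}\!\int\rho(t/\tau)\int W(b)E_{b,t}\,db\,\frac{dt}t .
\]

\begin{proposition}\label{p:upper}
For $W\in C_c^\infty(\cB_0)$ and $s\ge0$,
\[
\|\cH[W]P\Delta f\|\lesssim h^{s-3}\|\chi If\|_{H^s}+\tau|\tilde Pf|_2 .
\]
\end{proposition}
\begin{proof}
We first prove this bound for $P\cH[\partial_{b_j}W']\Delta f$, where $W'\in C_c^\infty(\cB)$. Apply $W'(b)P$ to \eqref{e:identity} and integrate in $b$. By \eqref{e:compose} and integration by parts in $b$,
\begin{equation}\label{e:applied}
-t^{-1}P\int\partial_{b_j}W'\,E\Delta f\,db=h^{-3}\cA_t[a_0+r]f .
\end{equation}
Here $a_0$ comes from $h^3\cL$ and is independent of $t$, while $r$ comes from $h^3R$.

We claim that $r\in t\cJ^3+h\cJ^2$. By \eqref{e:compose}, composition with $hX_i$ maps $\cJ^d$ to $\cJ^{d+1}$, and composition with $hT_\ell$ preserves $\cJ^d$. Consider a term $O(t^{j'})Y_1\cdots Y_l$ of $R$ with $l'$ horizontal factors. It contributes an element of $h^{3-l}t^{j'}\cJ^{l'}$, and its degree satisfies $2l-l'-j'\le2$. If $l=3$, then $j'+l'\ge4$ and $j'\ge1$, so the contribution is in $t\cJ^3$. If $l\le2$, then $2(2-l)+j'+l'\ge2$, so it is in $h\cJ^2$. This proves the claim.

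By Lemma \ref{l:reduce} we may therefore take $r=hr'$ with $r'\in\cJ^2$, after changing $a_0$. For $|t|\le\tau$ the term $\cA_t[r'](1-\tilde P)f$ is negligible. So Lemma \ref{l:bound} gives $h^{-3}\|\cA_t[r]f\|\lesssim|\tilde Pf|_2$. Integrate \eqref{e:applied} against $\rho(t/\tau)\,dt$ and apply Lemma \ref{l:local} to $a_0$. This proves the bound for $P\cH[\partial_{b_j}W']\Delta f$.

Now let $W\in C_c^\infty(\cB_0)$. The function $W(b)-W(-b)$ is compactly supported in the connected set $\cB$ and has integral zero. Hence it equals $\sum_j\partial_{b_j}W_j$ with $W_j\in C_c^\infty(\cB)$. Since $E_{-b,t}=E_{b,-t}$ and $\rho$ is even,
\[
2\cH[W]=\textstyle\sum_j\cH[\partial_{b_j}W_j],
\]
so the bound holds for $P\cH[W]\Delta f$.

It remains to commute $P$ with $\cH[W]$. We have $[E,P]=(EPE^{-1}-P)E$ and $\partial_t(EPE^{-1})=[V_t,EPE^{-1}]$. The last operator is uniformly bounded on $L^2$, with semiclassical wave front set within $O(t)$ of $\supp\beta$. Therefore $\|[\cH[W],P]\Delta f\|\lesssim\tau\|\Delta\tilde Pf\|\le\tau|\tilde Pf|_2$.
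\end{proof}

A single Hilbert transform is invertible, but an average of them need not be. The following lower bound loses $h^{-1/4}$, which is less than the gain $\tau$ in Proposition \ref{p:upper}. Fix a real $\chi_0\in C_c^\infty(\cB_0)$ equal to one near $\overline\cB_1\cup\overline\cB_2$.

\begin{proposition}\label{p:lower}
For $w=P\Delta f$ we have $\|w\|\lesssim h^{-1/4}\sum_i\|\cH[\chi_0^2v_i]w\|$.
\end{proposition}
\begin{proof}
Let $\Psi(y,b)=\chi_0(b)w(y)$, a function on $T^*M$. Cut off $H$ outside a neighborhood of $\supp\vartheta\times\supp\chi_0$, so that its Hamiltonian vector field $F$ is complete. Then $-iF$ is self-adjoint for the Liouville measure, which has the form $\varpi(y)\,dy\,db$. Let $\nu$ be the spectral measure of $\Psi$, and put $Q:=\int|\sigma|\,d\nu(\sigma)$. In $L^2(T^*M)$,
\begin{equation}\label{e:Psi}
F\Psi=\chi_0X_vw+O(\|w\|),\qquad \Psi\circ\Phi_t=\chi_0E_{b,t}w+O(|t|\,\|w\|).
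\end{equation}

\emph{Step 1: an upper bound for $Q$.} The function $m(\sigma)=\int\rho(t)\sin(\sigma t)\,dt/t$ is odd and bounded, and tends to $\pi$ as $\sigma\to\infty$. Thus $|\sigma|\le\sigma m(\tau\sigma)+C/\tau$. Let
\[
\Psi':=\mathrm{p.v.}\!\int\rho(t/\tau)\,\Psi\circ\Phi_t\,\frac{dt}t=i\,m(-i\tau F)\Psi .
\]
Then $\|\Psi'\|\le C\|w\|$ and $\langle\Psi',F\Psi\rangle=\int\sigma m(\tau\sigma)\,d\nu$. By \eqref{e:Psi},
\[
\langle\Psi',F\Psi\rangle=\sum_i\int\cH[\chi_0^2v_i]w\;\overline{X_iw}\;\varpi\,dy+O\big(\tau\|w\|\|Xw\|+\|w\|^2\big).
\]
Writing $\Theta=\sum_i\|\cH[\chi_0^2v_i]w\|$, we conclude that
\begin{equation}\label{e:Q1}
Q\le C\big(\Theta+\tau\|w\|\big)\|Xw\|+C\tau^{-1}\|w\|^2 .
\end{equation}

\emph{Step 2: $Q$ controls $w$.} We use a commutator of flows, as in \cite{H1}. Since $|e^{it\sigma}-1|^2\le2|t\sigma|$, we have $\|\Psi\circ\Phi_t-\Psi\|^2\le2|t|Q$. Over $\cB_1\cup\cB_2$ and for small $t$, this difference equals $E_{b,t}w-w$. So for each small $t>0$ there are $b\in\cB_1$ and $b'\in\cB_2$ with
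\[
\|E_{b,t}w-w\|+\|E_{b',t}w-w\|\le C(tQ)^{1/2}.
\]
The group commutator $E'$ of $E_{b,t}$ and $E_{b',t}$ then satisfies $\|E'w-w\|\le C(tQ)^{1/2}$.

The operator $E'$ is the pullback by a map $y\mapsto y+t^2Y(y)+O(t^3)$, where $Y=\pm[X_v,X_{v'}]$. By Taylor's formula,
\[
\|E'w-w-t^2Yw\|\le C\big(t^3\|w\|_{H^1}+t^4\|w\|_{H^2}\big)\lesssim(t^3h^{-1}+t^4h^{-2})\|w\| .
\]
By \eqref{e:H2}, $hY$ is elliptic on $U$, so $\|w\|\lesssim h\|Yw\|$. Take $t=\epsilon h^{1/2}$ with $\epsilon$ small and fixed. The Taylor error is then absorbed, and
\begin{equation}\label{e:Q2}
\|w\|\lesssim h^{1/4}Q^{1/2}.
\end{equation}

\emph{Step 3: $Q$ controls $Xw$.} The matrix $\int\chi_0^2v_iv_j\,db$ is positive definite, so \eqref{e:Psi} gives $\|Xw\|\le C(\|F\Psi\|+\|w\|)$. Since $Xw$ is localized at frequency $h^{-1}$, we also have $\|F^2\Psi\|\lesssim h^{-1}\|Xw\|+\|w\|$. For every $L>0$,
\[
\sigma^2\le Lh^{-1}|\sigma|+L^{-2}h^2\sigma^4 .
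\]
Integrate against $\nu$, take $L$ large to absorb the last term, and use \eqref{e:Q2}. This yields
\begin{equation}\label{e:Q3}
\|Xw\|\lesssim h^{-1/2}Q^{1/2}.
\end{equation}

Inserting \eqref{e:Q2} and \eqref{e:Q3} into \eqref{e:Q1} gives
\[
Q\lesssim h^{-1}\Theta^2+(\tau h^{-1/4}+\tau^{-1}h^{1/2})Q
\]
after Young's inequality. The bracket equals $h^{1/20}+h^{1/5}$, so $Q^{1/2}\lesssim h^{-1/2}\Theta$. Now apply \eqref{e:Q2}.
\end{proof}

The last ingredient is a microlocal case of the maximal estimate of Rothschild and Stein \cite{RS}. We include the proof to keep the constants uniform.

\begin{lemma}\label{l:sub}
$|Pf|_2\lesssim\|P\Delta f\|+h^{1/2}|\tilde Pf|_2$.
\end{lemma}
\begin{proof}
Let $w=Pf$, and let $Y=[X_v,X_{v'}]$ be as in \eqref{e:H2}. The symbol of $-ihY$ has one sign on $U$. G{\aa}rding's inequality and integration by parts give
\[
h^{-1}\|w\|^2\lesssim|\langle Yw,w\rangle|\lesssim\|Xw\|^2+\|w\|^2\lesssim\|\Delta w\|\|w\|+\|w\|^2 .
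\]
Hence $h^{-1}\|w\|+h^{-1/2}\|Xw\|\lesssim\|\Delta w\|$. Next, $[\Delta,X_i]=\sum_jY_jX_j+Y_0$ for some vector fields $Y_j$. Therefore
\[
\|X^2w\|^2\lesssim\sum_i|\langle\Delta X_iw,X_iw\rangle|+\|Xw\|^2
\lesssim\|\Delta w\|\big(\|X^2w\|+\|Xw\|\big)+h^{-1}\big(\|Xw\|+\|w\|\big)^2 .
\]
Thus $|w|_2\lesssim\|\Delta w\|$. Finally $[\Delta,P]=\sum_j\big(2[X_j,P]X_j+[X_j,[X_j,P]]\big)$. The commutators on the right are bounded and microlocalized in $\supp\beta$, so $\|[\Delta,P]f\|\lesssim\|X\tilde Pf\|+\|\tilde Pf\|\lesssim h^{1/2}|\tilde Pf|_2$.
\end{proof}

\section{Proofs of the Main Theorems}\label{s:proofs}

\subsection{The microlocal estimate}

\begin{proposition}\label{p:micro}
Let $(x_0,\eta_0)$ be visible from $\Gamma$. There are $\chi\in C_c^\infty(\Gamma)$ and a cutoff $\beta$, equal to one near $(x_0,\eta_0)$, such that for all $s\ge0$
\[
\|\Op(\beta)f\|\lesssim h^{s-9/4}\|\chi If\|_{H^s}.
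\]
The same $\beta$ and $\chi$ serve for all nearby structures, with locally uniform constants.
\end{proposition}
\begin{proof}
In case (V2), Lemma \ref{l:sub} and Propositions \ref{p:lower} and \ref{p:upper} give
\[
|Pf|_2\lesssim h^{s-13/4}\|\chi If\|_{H^s}+h^{1/20}|\tilde Pf|_2 .
\]
Given $N$, iterate this along a finite chain of cutoffs in $C_c^\infty(U)$, each equal to one near the support of the previous one. The last term is bounded by $|\tilde Pf|_2\le Ch^{-N-2}\|f\|_{H^{-N}}$, so after enough steps its contribution is $O(h^N)\|f\|_{H^{-N}}$. It remains to note that $\|Pf\|\le h|Pf|_2$.

Case (V1) is the classical elliptic one. Let $b_0$ be the covector $z$ of (V1). Take cutoffs $W\ge0$ near $b_0$ and $\beta_1\geq0$ near $(x_0,\eta_0)$, equal to one at these points. By Lemma \ref{l:open}(b) and the last paragraph of the proof of Lemma \ref{l:local},
\[
\Op(\beta_1)\int W\,If(\cdot,b)\,db=\Op(\beta_1)\iint W\rho(t/t_0)E_{b,t}f\,db\,dt
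\]
up to a negligible term. Changing variables by $\kappa=\kappa_{b,t}$, the right side becomes $\Op(a)f$ with
\[
a(y,\xi)=\iint e^{it\varphi/h}\,\beta_1(\kappa^{-1}y,\xi)\,|\det d\kappa^{-1}|\,W\rho(t/t_0)\,db\,dt,\qquad \varphi=p\cdot v+O(t).
\]
Since $p\ne0$, we may use $\varphi$ as a coordinate in place of one of the $v_i$. Stationary phase in $(t,\varphi)$ gives
\[
a=2\pi h\,\beta_1\int W\,\delta(p\cdot v)\,db+O(h^2)\quad\text{in }C^\infty .
\]
The leading coefficient is positive near $(x_0,\eta_0)$. An elliptic parametrix gives the estimate, with the better factor $h^{s-1}$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{t:WF} and \ref{t:stab}]
If $If$ is smooth on $\Gamma$, Proposition \ref{p:micro} gives $\|\Op(\beta)f\|=O(h^\infty)$. This proves Theorem \ref{t:WF}.

For Theorem \ref{t:stab}, note that visibility is invariant under scaling of $\eta$. Cover the covectors over $K$ with $1\le|\xi|\le2$ by finitely many sets $\{\beta=1\}^\circ$, and take one $\chi$ for all of them. By the Littlewood--Paley decomposition,
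\[
\|f\|^2_{H^{s-3}}\le C\sum_{h=2^{-j}}h^{6-2s}\sum_\beta\|\Op(\beta)f\|^2+C\|f\|^2_{H^{-N}} .
\]
Insert Proposition \ref{p:micro}. The resulting series $\sum h^{3/2}$ converges.
\end{proof}

\subsection{Analytic structures}
We use the following case of \cite[Theorem 1.1]{MST}. Let the structure be analytic, let $z\in\cG$ have unit speed, and let $\eta\ne0$ be conormal to $\gamma_z$ at time $0$. Assume the two Bolker conditions:
\begin{itemize}
\item[(i)] for each $t\ne0$, some variation of $\gamma_z$ through unit-speed geodesics has a Jacobi field $J$ with $J(t)$ tangent to $\gamma_z$ and $\eta(J(0))\ne0$;
\item[(ii)] $\eta$ does not annihilate all first variations of $\dot\gamma_z(0)$ among unit-speed geodesics through $\gamma_z(0)$.
\end{itemize}
If $f\in\mathcal E'(M^\circ)$ and $If=0$ near $z$, then $\eta$ is not in the analytic wave front set $\mathrm{WF}_a(f)$.

\begin{proof}[Proof of Theorem \ref{t:analytic}]
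Let $\eta$ and $z$ be as in (V1). By homogeneity we may take $z$ of unit speed. The variations in (ii) fill the orthogonal complement of $\dot\gamma_z(0)$ in $D$. Since $\eta|_D\ne0$ and $\eta(\dot\gamma_z(0))=0$, (ii) holds.

Suppose (i) fails at $t$. Then $\eta$ annihilates the projection of $d\Phi_{-t}\zeta$ for every vertical vector $\zeta$ at $\Phi_t(z)$ tangent to the energy surface. The same is true of the radial vector, for which the projection is a multiple of $\dot\gamma_z(0)$. So the image under $d\Phi_t$ of the vertical vector $\eta$ is symplectically orthogonal to the vertical space. It is therefore vertical, and $J_{z,\eta}(t)=0$, contrary to (V1).

Thus every covector in $\mathrm{WF}_a(f)$ annihilates $D$. Every exterior normal to $\supp f$ lies in $\mathrm{WF}_a(f)$ \cite[Theorem 8.5.6$'$]{H2}. By Bony's theorem \cite{Bo}, \cite[Theorem 8.5.11]{H2}, a closed set is invariant under the flow of any smooth vector field that is annihilated by all its exterior normals. So $\supp f$ is invariant under all horizontal flows. By Chow's theorem it is empty or all of $M^\circ$, and it is compact. Hence $f=0$. The last assertion follows from Proposition \ref{p:simple}.
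\end{proof}

\subsection{Injectivity and rigidity}

\begin{proof}[Proof of Theorem \ref{tA}]
The covectors with the property stated in Lemma \ref{l:min} form an open set containing the calibrated ones. By Proposition \ref{p:simple}, every nonzero covector over $K$ is visible from this set. By Lemma \ref{l:open}(c) and compactness, they are all visible from a relatively compact subset $\Gamma$ that is a finite union of coordinate balls.

Choose $\cN$ so small that every structure in it has the following properties. It has step two, all nonzero covectors over $K$ are visible from $\Gamma$, the geodesics of $\overline\Gamma$ cross $M$ and minimize length, and by Theorem \ref{t:stab}
\begin{equation}\label{e:fred}
\|f\|_{L^2}\le C\big(\|If\|_{H^3(\Gamma)}+\|f\|_{H^{-1}}\big),\qquad\supp f\subset K,
\end{equation}
with one constant $C$.

The kernel is smooth by Theorem \ref{t:WF}. It is finite dimensional by \eqref{e:fred} and the compactness of $L^2\to H^{-1}$. This proves (a). The ratio $\|f\|_{H^{-1}}/\|f\|_{L^2}$ tends to zero uniformly with the measure of $\supp f$, which proves (c).

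Suppose \eqref{e:stab} does not hold uniformly near a given structure. Then there are structures converging to it, with transforms $I_j$, and $f_j$ supported in $K$, such that $\|f_j\|_{L^2}=1$ and $\|I_jf_j\|_{H^3(\Gamma)}\to0$. A subsequence converges in $H^{-1}$ to some $f$, which is nonzero by \eqref{e:fred}. The adjoints $I_j^*$ converge on test functions in $C^\infty$ near $K$, so $If=0$ on $\Gamma$. Hence the given structure is not in $\cN_0$. This proves that $\cN_0$ is open and that \eqref{e:stab} holds locally uniformly on it. By Theorem \ref{t:analytic}, $\cN_0$ contains the analytic structures in $\cN$, so it is dense.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tB}]
Write $g_2=(1+f)^2g_1$ and $\delta=\sup|d_1-d_2|$. For $N$ large and $\varepsilon$ small, both metrics lie in $\cN$, and \eqref{e:stab} holds uniformly for the transform $I_1$ of $g_1$.

Let $z\in\Gamma$, and let $\gamma_1,\gamma_2$ be its geodesics for the two metrics. Denote by $L_j$ the length for $g_j$, and by $ds_1$ the arclength of $g_1$. Each $\gamma_j$ minimizes $L_j$, so
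\begin{equation}\label{e:twosided}
\int_{\gamma_1}f\,ds_1=L_2(\gamma_1)-L_1(\gamma_1)\ge-\delta,\qquad
\int_{\gamma_2}f\,ds_1=L_2(\gamma_2)-L_1(\gamma_2)\le\delta .
\end{equation}
The Hamiltonian vector fields differ by $O(\|f\|_{C^1})$. Hence so do the two curves and their velocities, and the two integrals differ by $O(\|f\|_{C^1}^2)$. Therefore
\[
|I_1f|\le C\big(\delta+\|f\|_{C^1}^2\big)\quad\text{on }\Gamma .
\]
Both $f$ and $I_1f$ are bounded in $C^{N-2}$. For $N$ large, interpolation and \eqref{e:stab} give
\[
\|f\|_{C^1}\le C\|f\|_{L^2}^{\sqrt\theta}\le C\|I_1f\|_{H^3(\Gamma)}^{\sqrt\theta}\le C\|I_1f\|_{L^\infty(\Gamma)}^{\theta}\le C\delta^\theta+C\|f\|_{C^1}^{2\theta}.
\]
Since $2\theta>1$, the last term is absorbed when $\varepsilon$ is small.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cC}]
Let $M$ be a larger concentric ball, simple by Example \ref{ex}. The estimate \eqref{e:stab} holds for functions supported in $\Omega$, uniformly near the given metric. This is Theorem \ref{tA}(b) for the group, which is analytic, and Theorem \ref{tA}(c) for the small ball. Write $g_2=(1+f)^2g_1$ on $\Omega$.

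We claim that $f$ vanishes to infinite order on $\partial\Omega$. Otherwise $f$ has a strict sign on $\Omega^\circ$ near some $y\in\partial\Omega$. Exchanging the metrics if necessary, assume it is positive. As $k\ge2$, some horizontal unit vector at $y$ is tangent to $\partial\Omega$. The squared Euclidean radius is strictly convex along the $g_2$-geodesic of zero charge in this direction, by Example \ref{ex} and continuity. Nearby geodesics therefore give chords through $\Omega^\circ$ that shrink to $y$. Short geodesics with bounded covector minimize length. Such a chord has strictly smaller $g_1$-length than $g_2$-length, which contradicts $d_1=d_2$.

Extend $g_1$ to $M$, close to the given metric, and extend $f$ by zero. For $z\in\Gamma$, each component of $\gamma_j\cap\Omega^\circ$ is a minimizing curve between points of $\partial\Omega$. Summing over the components gives \eqref{e:twosided} with $\delta=0$. The rest of the proof of Theorem \ref{tB} then gives $f=0$.
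\end{proof}

\section{Concluding Remarks}

We have not shown that the finite dimensional kernel in Theorem \ref{tA} is trivial for every smooth simple structure. Nor have we determined the optimal loss of derivatives. The proof gives any loss greater than $9/4$ in place of $3$.

In step three or more, Theorem \ref{t:WF} still applies. On a simple manifold it confines the wave front set of an element of the kernel to the annihilator of $D+[D,D]$. Those remaining covectors are handled here only for analytic structures. Treating them in the smooth case would require an analog of \eqref{e:L} that produces higher moments. Boundary rigidity outside a conformal class would require a version of Theorem \ref{t:stab} for tensor fields.

\begin{thebibliography}{99}
\bibitem{ABB} A. Agrachev, D. Barilari and U. Boscain, \emph{A Comprehensive Introduction to Sub-Riemannian Geometry}, Cambridge University Press, 2019.
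\bibitem{Bo} J.-M. Bony, Principe du maximum, in\'egalit\'e de Harnack et unicit\'e du probl\`eme de Cauchy pour les op\'erateurs elliptiques d\'eg\'en\'er\'es, \emph{Ann. Inst. Fourier} 19 (1969), 277--304.
\bibitem{F1} S. Flynn, Injectivity of the Heisenberg X-ray transform, \emph{J. Funct. Anal.} 280 (2021), 108886.
\bibitem{F2} S. Flynn, Injectivity and stability for the sub-Riemannian X-ray transform on H-type groups, arXiv:2312.00594.
\bibitem{FSU} B. Frigyik, P. Stefanov and G. Uhlmann, The X-ray transform for a generic family of curves and weights, \emph{J. Geom. Anal.} 18 (2008), 89--108.
\bibitem{GG} I. M. Gelfand and M. I. Graev, Crofton's function and inversion formulas in real integral geometry, \emph{Funct. Anal. Appl.} 25 (1991), 1--5.
\bibitem{Gr} H. Grauert, On Levi's problem and the imbedding of real-analytic manifolds, \emph{Ann. of Math.} 68 (1958), 460--472.
\bibitem{GU} A. Greenleaf and G. Uhlmann, Nonlocal inversion formulas for the X-ray transform, \emph{Duke Math. J.} 58 (1989), 205--240.
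\bibitem{Gu} V. Guillemin, On some results of Gelfand in integral geometry, \emph{Proc. Sympos. Pure Math.} 43 (1985), 149--155.
\bibitem{H1} L. H\"ormander, Hypoelliptic second order differential equations, \emph{Acta Math.} 119 (1967), 147--171.
\bibitem{H2} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I}, 2nd ed., Springer, 1990.
\bibitem{MST} M. Mazzucchelli, M. Salo and L. Tzou, A general support theorem for analytic double fibration transforms, arXiv:2306.05906.
\bibitem{Mu} R. G. Mukhometov and V. G. Romanov, On the problem of finding an isotropic Riemannian metric in an $n$-dimensional space, \emph{Dokl. Akad. Nauk SSSR} 243 (1978), 41--44.
\bibitem{PS} N. Peyerimhoff and E. Samiou, The X-ray transform on 2-step nilpotent Lie groups of higher rank, arXiv:1601.04614.
\bibitem{RS} L. P. Rothschild and E. M. Stein, Hypoelliptic differential operators and nilpotent groups, \emph{Acta Math.} 137 (1976), 247--320.
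\bibitem{SU} P. Stefanov and G. Uhlmann, Boundary rigidity and stability for generic simple metrics, \emph{J. Amer. Math. Soc.} 18 (2005), 975--1003.
\bibitem{St} R. S. Strichartz, $L^p$ harmonic analysis and Radon transforms on the Heisenberg group, \emph{J. Funct. Anal.} 96 (1991), 350--406.
\bibitem{UV} G. Uhlmann and A. Vasy, The inverse problem for the local geodesic ray transform, \emph{Invent. Math.} 205 (2016), 83--120.
\bibitem{Z} M. Zworski, \emph{Semiclassical Analysis}, American Mathematical Society, 2012.
\end{thebibliography}

\end{document}
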